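\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\def\P{{\mathbb P}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}\def\E{{\mathbb E}}\def\A{{\mathbb A}}
\def\fS{{\mathfrak S}}\def\cN{{\mathcal N}}\def\cT{{\mathcal T}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Manin's conjecture for quadric surface bundles]{Manin's conjecture\\ for stably irrational quadric surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_\Phi$ be the quadric surface bundle over $\P^m_\Q$ given by $\Phi(x;y,z)=0$, where $\Phi$ is a quadratic form in $y_1,y_2,y_3,z$ whose diagonal coefficients have degrees $d,d,d,d+2K$ in $x$. Suppose that $\Phi$ is general, that $\Phi(x;y,0)$ is positive definite for real $x\ne0$, and that $K/d$ exceeds an absolute constant. We show that
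\begin{itemize}
\item[(i)] Manin's conjecture holds for $X_\Phi$, with Peyre's constant and no exceptional set, if $m=2$ or if $m$ is large in terms of $d$;
\item[(ii)] these varieties include fourfolds, and also smooth Fano varieties, that are not stably rational over $\C$.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Manin's conjecture}
Manin's conjecture \cite{FMT}, as refined by Peyre \cite{Pe95,Pe03}, expresses the number of rational points of bounded height on a Fano or almost Fano variety in terms of its geometry. It makes no reference to rationality. Yet most known cases concern either geometrically rational varieties, or varieties within reach of the circle method \cite{Bi}, whose dimension is so large that their rationality is typically undecided. We know of no published proof of the conjecture for a variety that is known to be stably irrational over $\C$.

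Quadric surface bundles are a basic source of stably irrational varieties, by the work of Hassett, Pirutka and Tschinkel \cite{HPT} and Schreieder \cite{Sc18}. We count rational points on the bundles
\begin{equation}\label{X}
X=X_\Phi:\quad \Phi(x;y,z):=\tfrac12\,{}^t\!yA(x)y+z\,{}^tb(x)y+\tfrac12c(x)z^2=0 .
\end{equation}
Here $x=(x_0,\dots,x_m)$ with $m\ge2$, $y=(y_1,y_2,y_3)$, and $\Phi$ has integer coefficients. The entries of the symmetric matrix $A$, the entries of $b$, and $c$ are forms of degrees $d$, $d+K$ and $d+2K$ respectively, with $d,K\ge1$. The ambient space $\mathbf P$ is the $\P^3$-bundle over $\P^m$ obtained as the quotient of $\{x\ne0,\ (y,z)\ne0\}$ by the action
$$(\lambda,\mu)\cdot(x;y,z)=(\lambda x;\mu y,\mu\lambda^{-K}z)$$
of $\mathbb G_m^2$.

Let $L_1$, $L_2$ and $E=L_2-KL_1$ be the classes of the divisors $x_i=0$, $y_i=0$ and $z=0$. The nef cone of $\mathbf P$ is spanned by $L_1$ and $L_2$, and $X$ has the very ample class $dL_1+2L_2$. Suppose that $X$ is smooth. Since $\dim X=m+2\ge4$, the Lefschetz theorems give $\operatorname{Pic}X_{\overline\Q}=\Z L_1\oplus\Z E$ and a trivial geometric Brauer group. By adjunction,
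\begin{equation}\label{can}
-K_X=aL_1+2E=(m+1-d-K)L_1+2L_2,\qquad a:=m+1-d+K .
\end{equation}
The nef curve class $L_1^mL_2$ is zero on $L_1$ and positive on $E$, while $L_2^{m+1}$ is zero on $E$ and positive on $L_1$. Hence $L_1$ and $E$ span the effective cone. So for $a>0$ the variety $X$ is almost Fano in the sense of \cite{Pe03}, with $\alpha(X)=1/(2a)$ and $\beta(X)=1$. It is Fano if $K\le m-d$.

Let $H$ be the height attached to an adelic metric on $-K_X$, and let
$$\omega_H=\omega_\infty\prod_p(1-1/p)^2\omega_p$$
be the associated Tamagawa measure on $X(\A_\Q)$. The prediction for $X$ is as follows.

\medskip\noindent
{\bf Conjecture M.} {\it Suppose that $X$ is smooth and $a>0$. Outside a suitable thin set, the number of rational points of height at most $B$ is
$$\Big(\frac{\omega_H(X(\A_\Q))}{2a}+o(1)\Big)B\log B\qquad(B\to\infty).$$}

The closest earlier results are those of Browning and Heath-Brown \cite{BHB} on $\sum_{i=1}^4 x_iy_i^2=0$ and of Bonolis, Browning and Huang \cite{BBH} on certain quadric surface bundles over $\P^1$. These varieties are geometrically rational. The theorems of Schindler \cite{Schi} and Mignot \cite{Mi} on hypersurfaces in toric varieties of Picard rank two require fibres of large dimension.

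We insert an asymptotic formula for the representation numbers of a definite quadratic form into the counting function, and then sum the singular series. Liu, Wen and Wu \cite{LWW} use this technique for one fixed form in at least four variables. Here the form is ternary and varies with $x$. We therefore need the theorem of Iwaniec and Duke uniformly in the level, and we must average a conditionally convergent singular series over a sparse set of discriminants.

\subsection{Admissible forms}
Put
$$\Delta(x):=\det A(x),\qquad D(x):=\det\begin{pmatrix}A(x)&b(x)\\ {}^tb(x)&c(x)\end{pmatrix}.$$
These are forms of degrees $3d$ and $4d+2K$. We call $\Phi$ \emph{admissible} if
\begin{itemize}
\item[(A1)] $A(x)$ is positive definite for every real $x\neq0$, so that $d$ is even;
\item[(A2)] $X$ is smooth, and $\Delta$ and $D$ are absolutely irreducible;
\item[(A3)] either $m=2$ and $\operatorname{rank}A(x)\ge2$ on $\P^2(\overline\Q)$, or $m\ge21(d-1)2^d+6$ and the six entries of $A$ define a smooth complete intersection of codimension $6$.
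\end{itemize}
For these values of $m$, conditions (A2) and (A3) hold on a non-empty Zariski open set of forms. This follows from Bertini's theorem: symmetric matrices of corank at least $2$ have codimension $3$, so for general $\Phi$ the forms $\Delta$ and $D$ cut out smooth curves on a general plane. For even $d$, condition (A1) defines a non-empty open cone.

\subsection{The results}

\begin{theorem}\label{thm1}
There is an absolute constant $K_0$ with the following property. If $\Phi$ is admissible and $K\ge K_0d$, then Conjecture M holds for $X_\Phi$ with empty thin set. That is, for every anticanonical height $H$,
\begin{equation}\label{main}
\#\{\xi\in X(\Q):H(\xi)\le B\}=\Big(\frac{\omega_H(X(\A_\Q))}{2a}+o(1)\Big)B\log B .
\end{equation}
If $X(\A_\Q)\ne\emptyset$, these points are equidistributed in $X(\A_\Q)$ with respect to $\omega_H$.
\end{theorem}

\begin{theorem}\label{thm2}
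Let $n\ge2$ and $m=2^n+n-4$. Let $d\ge2$ be even and $2K\ge n$. Suppose that $n=2$ or $m\ge21(d-1)2^d+6$. Then there are admissible forms $\Phi$ such that $X_\Phi(\Q)\ne\emptyset$ and $X_\Phi$ is not stably rational over $\C$.
\end{theorem}

Theorem \ref{thm2} adapts a construction of Schreieder \cite{Sc19} to the family \eqref{X}. The two theorems have the following consequences.

\begin{corollary}\label{cor1}
There are smooth quadric surface bundles over $\P^2_\Q$, with big anticanonical class, that are not stably rational over $\C$ and satisfy \eqref{main} with a positive constant.
\end{corollary}

\begin{corollary}\label{cor2}
There are smooth Fano varieties over $\Q$ that are not stably rational over $\C$ and satisfy \eqref{main} with a positive constant.
\end{corollary}

We have not computed $K_0$. Condition (A1) allows us to work with holomorphic modular forms, and we do not treat indefinite $A$.

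\section{The equation $Q(v)=n$}

In this section $C$ and $\delta$ denote positive absolute constants that may change from line to line. Implied constants depend only on the weights of the modular forms involved.

\subsection{The number of solutions}
Let $Q(v)=\frac12{}^tvAv$ be a positive definite integral ternary form, and let $\Delta=\det A$. Let $h,q\ge1$ be integers, $v_0\in h^{-1}\Z^3$, and $N:=8h^2q^2\Delta$. Let $R$ be a homogeneous polynomial of degree $\nu$, harmonic with respect to $Q$, such that $|R|\le1$ on $Q=1$. For rational $n>0$ put
$$r_R(n):=\sum_{v\in v_0+q\Z^3,\ Q(v)=n}R(v/\sqrt n),\qquad
\mathcal E(n):=\frac{2^{5/2}\pi\sqrt n}{\sqrt\Delta}\prod_p\sigma_p(n).$$
Here $\sigma_p(n)$ is the volume of $\{v\in v_0+q\Z_p^3:Q(v)=n\}$ for the Leray measure $|dv/dQ|_p$, and the factor in front is the corresponding volume of the real ellipsoid. Products over primes are taken in increasing order. For $p\nmid N$ and $i\ge0$ we have the classical formulae
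\begin{equation}\label{good}
\sigma_p(n)=\begin{cases}1+p^{-1}+(\chi-1)p^{-i-1}&\text{if }v_p(n)=2i,\\ (1+p^{-1})(1-p^{-i-1})&\text{if }v_p(n)=2i+1,\end{cases}
\end{equation}
where $\chi$ is the Legendre symbol of $-2\Delta np^{-2i}$. We call $n$ \emph{exceptional} if $v_p(n)$ is even for all $p\nmid N$.

The next result is a uniform version of the theorem of Duke and Schulze-Pillot \cite{DSP}. We include a proof because we can impose no restriction on the square factors of $n$.

\begin{proposition}\label{tern}
If $\nu\ge1$, then $r_R(n)\ll N^Cn^{1/2-\delta}$. Moreover
$$r_1(n)=\mathcal E(n)+U(n)+O(N^Cn^{1/2-\delta}),$$
where $|U(n)|\le\mathcal E(n)$, and $U(n)=0$ unless $n$ is exceptional.
\end{proposition}

\begin{proof}
The series
$$\theta(\mathfrak z)=\sum_{v\in v_0+q\Z^3}R(hv)\,e(h^2Q(v)\mathfrak z)$$
is a modular form of weight $\nu+\frac32$ on $\Gamma_1(N)$, and it is cuspidal if $\nu\ge1$ \cite[\S2]{Sh73}. Its coefficient of index $l=h^2n$ is $l^{\nu/2}r_R(n)$. This is $O(l^{(\nu+3)/2})$ by a packing argument, since $hv\in\Z^3$ and $Q\ge1$ on $\Z^3\setminus\{0\}$. The first assertion now follows from Lemmas \ref{norm} and \ref{coef} below.

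Let $R=1$. We use Siegel's theorem for lattice cosets \cite{vdB,Sh04}. It states that the weighted average $\theta_{\rm gen}$ of the theta series in the genus of the coset has coefficients $\mathcal E(l/h^2)$, and that $\theta-\theta_{\rm gen}$ is a cusp form. The packing bound holds for every member of the genus. So the same two lemmas give the stated formula, with $U(n)$ the coefficient of index $h^2n$ in a linear combination of unary theta series.

Write $h^2n=tj^2$ with $t$ squarefree. By \eqref{unary}, $U(n)=0$ unless $t\mid N$, and $U(n)/j$ is an odd function of $j$ modulo $N$ for fixed $t$. Suppose that $t\mid N$, and let $j_1$ be the part of $j$ prime to $N$. Fix a sign and a large $i$. Put $n'=n\ell^2/j_1^2$, where $\ell$ runs over the primes with $\ell\equiv\pm j_1\pmod{N^i}$. Then
$$U(n')/\sqrt{n'}=\pm U(n)/\sqrt n.$$
For $p\mid N$ we have $\sigma_p(n')=\sigma_p(n)$, as $\sigma_p$ is locally constant on $\Q_p^*$. For $p\nmid N\ell$ we have $\sigma_p(n')\le\sigma_p(n)$ by \eqref{good}, and the factors at $\ell$ tend to $1$. Dividing $r_1(n')\ge0$ by $\sqrt{n'}$ and letting $\ell\to\infty$, we obtain $\mathcal E(n)\pm U(n)\ge0$.
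\end{proof}

\subsection{Coefficients of cusp forms}
Let $4\mid N$. Let $f=\sum a(l)e(l\mathfrak z)$ be a cusp form of weight $\kappa\in\frac12\Z$ on $\Gamma_1(N)$, and let $\|f\|$ be its Petersson norm. The normalization of this norm affects only the value of $C$.

\begin{lemma}\label{norm}
Let $c\ge0$ be an absolute constant. If $|a(l)|\le l^{\kappa/2+c}$ for all $l$, then $\|f\|\ll N^C$.
\end{lemma}

\begin{proof}
It suffices to bound the invariant function $F(\mathfrak z)=(\Im\mathfrak z)^{\kappa/2}|f(\mathfrak z)|$. The Fourier expansion gives $F(\mathfrak z)\ll(\Im\mathfrak z)^{-c-1}$. Every coset of $\Gamma_1(N)$ in $SL_2(\Z)$ contains a matrix $\gamma$ whose bottom entries are $O(N)$ and $O(N^2)$. If $\mathfrak z$ is in the standard fundamental domain and $\Im\mathfrak z\le N$, then $\Im\gamma\mathfrak z\gg N^{-4}$, so $F(\gamma\mathfrak z)\ll N^{4c+4}$. On varying $\gamma$, this holds on the whole line $\Im\mathfrak z=N$. Finally $f|\gamma$ is a holomorphic function of $e(\mathfrak z/4N)$ that vanishes at the origin, so Schwarz's lemma extends the bound to $\Im\mathfrak z>N$.
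\end{proof}

The unary theta series of weight $\frac32$ and level $N$ are
\begin{equation}\label{unary}
\sum_{j\ge1}\psi(j)\,j\,e(t'j^2\mathfrak z),\qquad \psi\text{ an odd character modulo }r,\quad 4r^2t'\mid N .
\end{equation}

\begin{lemma}\label{coef}
Let $\kappa=\lambda+\frac12$ with an integer $\lambda\ge1$. If $\lambda=1$, suppose that $f$ is orthogonal to the series \eqref{unary}. Then $a(l)\ll N^C\|f\|\,l^{\lambda/2-\delta}$ for all $l\ge1$.
\end{lemma}

\begin{proof}
We may assume that $f$ has a character $\chi$ and that $\|f\|=1$. Write $l=tj^2$ with $t$ squarefree. We use three known results.

(a) One has $a(tj^2)\ll (Nj)^Ct^{\lambda/2-\delta}j^\lambda$. This is a weak form of the bound of Iwaniec \cite{Iw} and Duke \cite{Du}, with the dependence on the level given in \cite[Corollary 2]{BH} and \cite[Theorem 1]{Wa}.

(b) Let $\chi_t=\chi\cdot\big(\frac{(-1)^\lambda t}{\cdot}\big)$. The numbers
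$$a_t(j)=\sum_{r\mid j}\chi_t(r)r^{\lambda-1}a(tj^2/r^2)$$
are the coefficients of a cusp form $f_t$ of weight $2\lambda$, level $N$ and character $\chi^2$. This is the Shimura lift \cite{Sh73,Ni,Ci}.

(c) The Petersson formula and Weil's bound for Kloosterman sums give $a_t(j)\ll N^C\|f_t\|j^{\lambda-1/5}$; see \cite[Chapter 14]{IK}.

By (a) we have $a_t(j)\ll N^Ct^{\lambda/2-\delta}j^{\lambda+C}$. Lemma \ref{norm} then gives $\|f_t\|\ll N^Ct^{\lambda/2-\delta}$. By (c) and M\"obius inversion,
$$a(tj^2)=\sum_{r\mid j}\mu(r)\chi_t(r)r^{\lambda-1}a_t(j/r)\ll N^Ct^{\lambda/2-\delta}j^{\lambda-1/6}.$$
This proves the lemma.
\end{proof}

\section{Local densities}

In Sections 3--5 the form $\Phi$ is admissible, and all constants may depend on it. We write $|x|$ for the maximum norm. By (A1), $\Delta(x)\asymp|x|^{3d}$. Completing the square turns \eqref{X} into
\begin{equation}\label{square}
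Q_x(y+zA^{-1}b)=n,\qquad Q_x(v):=\tfrac12{}^tvA(x)v,\qquad n:=-\frac{z^2D(x)}{2\Delta(x)} .
\end{equation}
Let $x\in\Z^{m+1}$ be primitive with $D(x)<0$, and let $z$ be a non-zero integer. Let $\sigma_p(x,z)$ be the Leray volume of the set of solutions $y\in\Z_p^3$. Put $\chi_x(p)=\big(\frac{D(x)}p\big)$ for odd $p$, and $\chi_x(2)=0$. Let $\gamma(x)$ be the greatest common divisor of the $2\times2$ minors of $A(x)$.

\begin{lemma}\label{local}
The following hold.
\begin{itemize}
\item[(i)] If $p\nmid2z\Delta D$, then $\sigma_p(x,z)=1+\chi_x(p)/p$.
\item[(ii)] If $p\nmid2\Delta$ or $p\nmid2zD$, then $\sigma_p(x,z)=1+O(1/p)$.
\item[(iii)] For every $p$, we have $\sigma_p(x,z)\ll(1+v_p(\Delta))\,p^{v_p(\gamma)/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $p\nmid2\Delta$ we apply \eqref{good}. If $p\nmid2zD$, the solutions modulo $p$ form a smooth quadric surface with a plane section removed, which has $p^2+O(p)$ points. This proves (i) and (ii).

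For (iii) we diagonalize $Q_x$ over $\Z_p$ as $\sum\alpha_iw_i^2$ with $|\alpha_1|_p\ge|\alpha_2|_p\ge|\alpha_3|_p$. For odd $p$ we have $v_p(\alpha_1\alpha_2)=v_p(\gamma)$ and $v_p(\alpha_3)\le v_p(\Delta)$. For $p=2$ we first pass to a sublattice of index at most $2$, and these relations hold up to $O(1)$. Each $w_i$ runs over a coset of $\Z_p$ in $\Q_p$. The Leray measure is $dw_2\,dw_3/|2\alpha_1w_1|_p$, and $(w_2,w_3)$ determines $w_1$ up to sign. Hence
$$\sigma_p(x,z)\ll|\alpha_1\alpha_2|_p^{-1/2}\iint|w_2^2-t|_p^{-1/2}\,dw_2\,dw_3,\qquad t:=\frac{n-\alpha_3w_3^2}{\alpha_2}.$$
For any $\rho\in\overline\Q_p$ and $r>0$, the set $\{w\in\Q_p:|w-\rho|_p\le r\}$ has measure at most $r$. It follows that the range $|w_2|_p\le|t|_p^{1/2}$ contributes $O(1)$ to the inner integral. On the remaining range the integrand is $|w_2|_p^{-1}$. So the inner integral is $O(1+\max(0,v_p(t)))$. Factoring $t$ as a polynomial in $w_3$ and using the same measure bound, we see that this integrates to $O(1+v_p(\alpha_3))$.
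\end{proof}

\begin{lemma}\label{minors}
The sum of $\gamma(x)^{2/3}$ over primitive $x$ with $|x|\le T$ is $O(T^{m+1})$.
\end{lemma}

\begin{proof}
If $m=2$, the minors have no common zero, so $\gamma(x)\ll1$ by the Nullstellensatz.

In the other case of (A3), the locus where the Jacobian of the six entries of $A$ drops rank has affine dimension at most $6$, and $m+1-6>6\cdot7\,(d-1)2^{d-1}$. So Birch's theorem \cite[Theorem 1]{Bi} applies. It shows that $A(x)=A_0$ has $O(T^{m+1-6d})$ solutions with $|x|\le T$, uniformly in $A_0$. It therefore suffices to prove that
\begin{equation}\label{mat}
\sum\gamma(A_0)^{2/3}\ll W^6,
\end{equation}
where $A_0=(a_{ij})$ runs over the positive definite integral matrices with $|a_{ij}|\le W$.

Suppose first that $A_0$ has coprime entries. Its elementary divisors show that $\gamma^2\mid\det A_0$, so $\gamma\ll W^{3/2}$. Fix $\gamma$ and $h=(a_{11},\gamma)\le W$. Then $h$ divides $a_{12}^2$ and $a_{13}^2$, so there are $O(W^3/h^2)$ first rows. The first row determines the other three entries modulo $\gamma/h$. Thus the number of matrices with given $\gamma$ is
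$$\ll\sum_{h\mid\gamma}\frac{W^3}{h^2}\Big(1+\frac{Wh}\gamma\Big)^3\ll_\varepsilon W^3+W^6\gamma^{-2+\varepsilon}.$$
These matrices contribute $O(W^6)$ to \eqref{mat}. Those of content $r$ then contribute $O(r^{4/3}(W/r)^6)$, and we sum over $r$.
\end{proof}

\section{Mean values of the singular series}

Put
$$\fS(x,z):=\prod_p\sigma_p(x,z),\qquad \fS_P(x,z):=\prod_{p\le P}\sigma_p(x,z).$$
For $T,Z\ge1$, let $\E$ denote $(T^{m+1}Z)^{-1}$ times the sum over primitive $x$ with $|x|\le T$ and $D(x)<0$, and over $0<|z|\le Z$. The \emph{density} of a set is the value of $\E$ on its indicator function. We call $x$ \emph{$q$-exceptional} if $v_p(D(x))$ is even for all $p\nmid2q\Delta(x)$.

\begin{proposition}\label{mean}
The following hold uniformly in $Z\ge1$.
\begin{itemize}
\item[(i)] $\E\,\fS^{5/4}\ll1$. Also $\limsup_{T\to\infty}\E\,\fS_P^{5/4}\ll1$, uniformly in $P$.
\item[(ii)] $\lim_{P\to\infty}\limsup_{T\to\infty}\E\,|\fS-\fS_P|=0$.
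\item[(iii)] For fixed $q$, the $q$-exceptional $x$ contribute $o(1)$ to $\E\,\fS$ as $T\to\infty$.
\end{itemize}
\end{proposition}

By (A2) and the Lang--Weil estimate, the mean of $\chi_x(p)$ over $x$ modulo $p$ is $O(p^{-1/2})$. The proportion of $x$ modulo $p$ with $p\mid\Delta D$ is $O(1/p)$, and the proportion with $p\mid(\Delta,D)$ is $O(1/p^2)$. We first dispose of the large primes.

\begin{lemma}\label{tail}
There is a constant $c\ge2$ and a parameter $Y\asymp(\log T)^c$ such that
$$\Lambda(x):=\prod_{p>Y}(1+\chi_x(p)/p)=1+o(1)\qquad(T\to\infty)$$
uniformly outside a set of density $O(T^{-1/4})$. On that set $\Lambda(x)\ll(\log T)^2$.
\end{lemma}

\begin{proof}
Let $\chi^*$ be the character of $\Q(\sqrt{D(x)})$. Its conductor is at most some $V\asymp T^{4d+2K}$. It agrees with $\chi_x$ except at the $O(\log T)$ primes dividing $2D(x)$, and these affect $\Lambda(x)$ by a factor $1+o(1)$. The last assertion follows from $L(1,\chi^*)\ll\log V$.

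By \cite[Proposition 2.2]{GS}, for each $\varepsilon>0$ there is a $c\ge2$ such that
$$L(1,\chi)=(1+o(1))\prod_{p\le(\log V)^c}(1-\chi(p)/p)^{-1}$$
for all but $O(V^\varepsilon)$ primitive characters of conductor at most $V$. Take $Y=(\log V)^c$, with $\varepsilon$ so small that there are $O(T^{1/8})$ exceptions. If $x$ gives rise to a fixed exceptional $\chi^*$, then $\chi_x(p)\ne-\chi^*(p)$ whenever $\chi^*(p)\ne0$. This excludes a proportion $\frac12+O(p^{-1/2})$ of the classes modulo $p$, for all but $O(\log T)$ primes. The large sieve \cite[Chapter 12]{Se} with $p\le\sqrt T$ bounds the density of such $x$ by $O(T^{-1/2}\log T)$. We sum over the exceptions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mean}]
(i) Let $g$ be the largest divisor of $\Delta(x)$ composed of primes dividing $2zD(x)$, and let $\tau$ be the divisor function. Lemma \ref{local} gives, for some constant $C$,
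\begin{equation}\label{major}
\fS(x,z)\ll\gamma(x)^{1/2}\cdot\tau(g)^C\cdot\prod_{p\mid z}\Big(1+\frac Cp\Big)\cdot\prod_ph_p(x),
\end{equation}
where $h_p(x):=(1+\chi_x(p)/p)(1+C\,1_{p\mid\Delta D}/p)$. The same bound holds for $\fS_P$ with the last product restricted to $p\le P$. Since $\frac58<\frac23$, H\"older's inequality and Lemma \ref{minors} reduce us to showing that each of the last three factors has bounded moments of every order $j$. This is standard for the product over $p\mid z$. For the other two we may assume that $T$ is large.

The mean of $h_p^j$ modulo $p$ is $1+O_j(p^{-3/2})$, and the product of the primes $p\le\frac12\log T$ is less than $T$. So, by the Chinese remainder theorem, the product of $h_p$ over any set of these primes has $j$th moment $O_j(1)$. The primes $\frac12\log T<p\le Y$ contribute a bounded factor by Mertens' theorem. The primes $p>Y$ contribute $O(\Lambda(x))$. This is bounded outside the exceptional set of Lemma \ref{tail}, and on that set the whole product is $(\log T)^{O(1)}$.

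For $\tau(g)$ we use van der Corput's inequality \cite{La}: for each $\eta>0$, every $g$ has a divisor $r\le g^\eta$ with $\tau(g)\le(2\tau(r))^{O_\eta(1)}$. As $g\ll T^{3d}$, this gives
$$\tau(g)^{Cj}\ll\sum_{r\mid g,\ r\le T}\tau(r)^{C'}$$
for some $C'=C'(j)$. The coefficient of $x_0^{3d}$ in $\Delta$ is non-zero, so $p^i\mid\Delta(x)$ for a proportion $O(p^{-i/(3d)})$ of the classes modulo $p^i$. Also, the density of $r_1\mid z$ is $O(1/r_1)$ for every $r_1$. Splitting the odd primes of $r$ according as they divide $z$ or $D$, we find that for $r\le T$ the density of $r\mid g$ is
$$\ll\prod_{p^i\|r}C\min\big(p^{-2},p^{-i/(3d)}\big).$$
This is summable against $\tau(r)^{C'}$, which proves (i).

(ii) By (i) and H\"older's inequality, it suffices to show that $\prod_{p>P}\sigma_p$ is close to $1$ outside a set of small density, when first $T$ and then $P$ tend to infinity. Since $\Delta(x)D(x)$ has $O(1)$ prime factors exceeding $T$,
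\begin{equation}\label{recip}
\E\sum_{p>P,\ p\mid z\Delta D}\frac1p\ll\frac1P+\frac1T .
\end{equation}
The same bound holds for the density of pairs such that some $p>P$ divides $(\Delta,z)$, as one sees by summing over $z$ first. The forms $\Delta$ and $D$ are coprime. So by Ekedahl's sieve \cite{Ek}, the upper density of the $x$ such that some $p>P$ divides $(\Delta,D)$ tends to $0$ as $P\to\infty$.

Outside these two sets and that of Lemma \ref{tail}, Lemma \ref{local} gives
$$\log\prod_{p>P}\sigma_p=\sum_{P<p\le Y}\frac{\chi_x(p)}p+O\Big(\frac1P+\sum_{p>P,\ p\mid z\Delta D}\frac1p\Big)+o(1).$$
The mean square of the first sum, taken over all $|x|\le T$, is
$$\ll\sum_{p>P}p^{-2}+\Big(\sum_{p>P}p^{-3/2}\Big)^2+\frac{Y^{O(1)}}T\ll\frac1P+o(1).$$
Together with \eqref{recip}, this proves (ii).

(iii) By Lang--Weil and Hensel's lemma, the proportion of $x$ modulo $p^2$ with $p\,\|\,D(x)$ and $p\nmid\Delta(x)$ is $(1+o(1))/p$ as $p\to\infty$. A $q$-exceptional $x$ avoids these classes for every $p\nmid2q$. Since $\sum1/p$ diverges, such $x$ have density $o(1)$. Now apply (i) and H\"older's inequality.
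\end{proof}

\section{Proof of Theorem \ref{thm1}}

\subsection{Passage to the torsor}
Let $\cT$ be the scheme $\{\Phi=0,\ x\ne0,\ (y,z)\ne0\}$, and let $\mu_v$ be its Leray measure at the place $v$. A point of $\cT(\Z)$ is a solution with $x$ and $(y,z)$ primitive. Exactly four of them lie over each point of $X(\Q)$. By (A1), $z$ does not vanish on $\cT(\R)$, and the projection of $\cT(\R)$ to $\{(x,z):x\ne0,\ z\ne0\}$ is proper. Hence, by \eqref{can},
$$H_0:=|x|^az^2$$
is an anticanonical height.

The Leray form on $\cT$ is the product of the invariant form on the fibres $\mathbb G_m^2$ and a generator of the canonical bundle of $X$. For the metric defining $H_0$, this generator has norm $1$ on $\cT(\Z_p)$ and at the real points with $|x|=|z|=1$. We obtain the usual expressions for the local Tamagawa measures (compare \cite{Sa}):
\begin{align}
\int_{\cT(\Z_p)}f_p\,d\mu_p&=(1-1/p)^2\,\omega_p(f_p),\label{tamp}\\
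\int_{\cT(\R)}f_\infty\Psi(\log|x|,\log|z|)\,d\mu_\infty&=4\,\omega_\infty(f_\infty)\iint\Psi(t,u)e^{at+2u}\,dt\,du,\label{taminf}
\end{align}
for functions $f_v$ on $X(\Q_v)$. In particular $\mu_{\rm fin}:=\prod_p\mu_p$ converges on $\cT(\widehat\Z)$.

\subsection{Counting in boxes}
Let $w\in C_c(\cT(\R))$, and let $\varphi$ be locally constant on $\cT(\widehat\Z)$. Put
$$\cN(T,Z):=\sum_{(x,y,z)\in\cT(\Z)}\varphi(x,y,z)\,w\Big(\frac xT,\frac y{T^KZ},\frac zZ\Big).$$

\begin{proposition}\label{box}
There is an absolute constant $K_0$ such that, if $K\ge K_0d$, then $\cN(T,Z)\ll_{w,\varphi}T^aZ^2$ for $T,Z\ge1$, and
$$\cN(T,Z)=\big(\mu_\infty(w)\mu_{\rm fin}(\varphi)+o(1)\big)T^aZ^2\qquad(\min(T,Z)\to\infty).$$
\end{proposition}

\begin{proof}
Suppose first that $w$ is the product of a compactly supported continuous function of $(x,z)$ and a polynomial in $y$. Let $\psi$ be a function of $(x,y,z)$ modulo $q$. Define $\cN^\psi(T,Z)$ like $\cN(T,Z)$, but with $\psi$ in place of $\varphi$ and without requiring $(y,z)$ to be primitive.

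There are $O(T^{m+1}Z)$ pairs $(x,z)$ in the sum, and they satisfy $|x|\asymp T$ and $|z|\asymp Z$. By \eqref{square}, a pair with $D(x)\ge0$ admits at most one $y$. For a pair with $D(x)<0$, the weight is a bounded polynomial of bounded degree on the ellipsoid \eqref{square}. It is therefore the sum of its mean value and of boundedly many bounded spherical harmonics of bounded positive degree.

We apply Proposition \ref{tern} to each class of $y$ modulo $q$, with $h=\Delta(x)$. Then
$$N=8q^2\Delta^3\ll_qT^{9d},\qquad n\ll Z^2T^{d+2K},$$
and $n$ is exceptional exactly when $x$ is $q$-exceptional. With the absolute constants $C$ and $\delta$ of that proposition, the error for each pair is
$$\ll T^{9dC}(Z^2T^{d+2K})^{1/2-\delta}\ll ZT^{K-d}(TZ)^{-2\delta},$$
provided that $K\ge K_0d$ with $K_0$ large enough. We may assume $\delta<\frac14$, so that this also covers the pairs with $D(x)=0$.

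Let $G(x,z)$ be the Leray integral of $w$ over the real fibre above $(x,z)$. This function is continuous and compactly supported, it vanishes where $D(x)\ge0$, and $\iint G=\mu_\infty(w)$. By homogeneity, the corresponding integral of the rescaled weight is $ZT^{K-d}G(x/T,z/Z)$. Define $\fS^\psi$ and $\fS_P^\psi$ by inserting $\psi$ into the $p$-adic integrals, where $P$ is at least the largest prime factor of $q$. We obtain
\begin{equation}\label{flat}
\frac{\cN^\psi(T,Z)}{T^aZ^2}=\frac1{T^{m+1}Z}\sum_{x,z}G\Big(\frac xT,\frac zZ\Big)\fS^\psi(x,z)+O\big(\mathcal R+(TZ)^{-2\delta}\big).
\end{equation}
Here $\mathcal R$ is the contribution of the $q$-exceptional $x$ to $\E\,\fS$, with $T$ and $Z$ replaced by constant multiples. By Proposition \ref{mean}(i),
\begin{equation}\label{upper}
\cN^\psi(T,Z)\ll T^aZ^2 .
\end{equation}
This holds for all $Z>0$, since the sum is empty unless $Z\gg1$. Any $w$ is majorized by a compactly supported function of $(x,z)$, so the first assertion follows. By \eqref{upper} and the Stone--Weierstrass theorem, it suffices to prove the second assertion for $w$ of the above shape.

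For large $P$, take $\psi$ to be $\varphi$ times the indicator of the condition that no $p\le P$ divides $(y,z)$. By \eqref{upper} with $\psi=1$,
$$\cN(T,Z)-\cN^\psi(T,Z)\ll\sum_{p>P}T^a(Z/p)^2\ll T^aZ^2/P .$$
In \eqref{flat} we have $\mathcal R=o(1)$ by Proposition \ref{mean}(iii). Also $|\fS^\psi-\fS_P^\psi|\le\|\varphi\|_\infty|\fS-\fS_P|$. So Proposition \ref{mean}(ii) lets us replace $\fS^\psi$ by $\fS_P^\psi$, with an error whose upper limit tends to $0$ as $P\to\infty$.

The function $\fS_P^\psi$ of $(x,z)\in\prod_{p\le P}\Z_p^{m+2}$ is locally constant outside the null set where a component of $zD(x)$ vanishes. It is uniformly integrable by Proposition \ref{mean}(i). As $T,Z\to\infty$, the pairs $(x,z)$ with $x$ primitive equidistribute in real regions and residue classes. So the main term, with $\fS^\psi_P$ in place of $\fS^\psi$, tends to
$$\mu_\infty(w)\prod_{p>P}(1-p^{-m-1})\int_{\prod_{p\le P}\cT(\Z_p)}\varphi\prod_{p\le P}d\mu_p .$$
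Letting $P\to\infty$ completes the proof.
\end{proof}

\subsection{Completion of the proof}
Let $f=f_\infty\varphi$ be a function on $X(\A_\Q)$, with $f_\infty\ge0$ continuous and $\varphi\ge0$ locally constant. For $\Psi\in C_c(\R^2)$, Proposition \ref{box} and \eqref{tamp}--\eqref{taminf} give
$$\sum_{\xi\in X(\Q)}f(\xi)\Psi\Big(\log\frac{|x|}T,\log\frac{|z|}Z\Big)=T^aZ^2\Big(\omega_{H_0}(f)\iint\Psi(t,u)e^{at+2u}\,dt\,du+o(1)\Big).$$
By approximation from above and below, this also holds when $\Psi$ is the indicator function of a parallelogram.

For integers $i,j\ge0$, let $S_{ij}$ be the sum of $f(\xi)$ over the points with
$$e^i\le|x|<e^{i+1},\qquad Be^{-j-1}<H_0(\xi)\le Be^{-j}.$$
Take $T=e^i$ and $Z=(Be^{-j-ai})^{1/2}$. Then $S_{ij}=0$ if $Z<1$, and $S_{ij}\ll Be^{-j}$ in all cases. Moreover
$$S_{ij}=\big(\tfrac12(1-e^{-1})\,\omega_{H_0}(f)+o(1)\big)Be^{-j}$$
as $i$ and $\log B-j-ai$ tend to infinity. For each fixed $j$, this applies to all but $o(\log B)$ of the indices $i\le a^{-1}\log B$. Summing over $i$, and then over $j$ by dominated convergence, we get
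$$\sum_{H_0(\xi)\le B}f(\xi)=\Big(\frac{\omega_{H_0}(f)}{2a}+o(1)\Big)B\log B .$$
By linearity and uniform approximation, this holds for all continuous $f$. This is Theorem \ref{thm1} for $H_0$.

Any other anticanonical height is $H=\rho H_0$ with $\rho$ positive and continuous on $X(\A_\Q)$, and then $\omega_H=\rho^{-1}\omega_{H_0}$. The result for $H$ follows on using a partition of unity on whose pieces $\rho$ is almost constant. \qed

\section{Proofs of Theorem \ref{thm2} and Corollaries \ref{cor1} and \ref{cor2}}

All cohomology groups below have coefficients in $\Z/2$. We use the following criterion of Schreieder \cite[Proposition 3.1]{Sc19}, together with the fact that stably rational varieties admit a decomposition of the diagonal.

\begin{lemma}\label{crit}
Let a proper geometrically integral variety $X$ degenerate, over a discrete valuation ring, to a proper variety $X_0$ over an algebraically closed field $k$ of characteristic different from $2$. Let $X_0'\to X_0$ be a smooth alteration of odd degree. Suppose that there is a non-zero class in $H^n_{\rm nr}(k(X_0)/k)$ whose pull-back restricts to zero in $H^n(k(V))$, for every subvariety $V\subset X_0'$ lying over the singular locus of $X_0$. Then $X$ is not geometrically stably rational.
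\end{lemma}

Such alterations exist by Gabber's theorem \cite{IT}. The special fibre below is modelled on those of \cite{Sc19}, and for $n=2$ on that of \cite{HPT}.

\subsection{The special fibre}
For $\epsilon\in\{0,1\}^n$ write $x^\epsilon=x_1^{\epsilon_1}\cdots x_n^{\epsilon_n}$ and $|\epsilon|=\sum\epsilon_i$. Since $m-n=2^n-4$, we may label the variables $x_{n+1},\dots,x_m$ as $u_\epsilon$, where $\epsilon$ runs over the vectors not supported on $\{1,2\}$. Put
$$G=\sum_{i=0}^nx_i^{K+d/2},\qquad g=G^2+x_0^{d+2K-n}x_1\cdots x_n,$$
$$\Phi_0=x_0^{d-2}(x_0x_1y_1^2+x_0x_2y_2^2+x_1x_2y_3^2)+z^2\Big(g+\sum_\epsilon x_0^{d+2K-2-|\epsilon|}x^\epsilon u_\epsilon^2\Big).$$
Let $k=\overline{\mathbb F}_3$, and let $X_0\subset\mathbf P_k$ be given by $\Phi_0=0$. Put $t_i=x_i/x_0$ and $F=k(t_1,\dots,t_n)$. Consider
$$\alpha=(t_1,\dots,t_n)\in H^n(F),\qquad \pi=\bigotimes_{i=1}^n\langle1,t_i\rangle=\langle1\rangle\perp\pi' .$$
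Over any extension of $F$, the symbol $\alpha$ vanishes if and only if the Pfister form $\pi$ is isotropic, and then $\pi$ is hyperbolic; see \cite[Chapter X]{Lam} and \cite{Vo}. Taking successive residues shows that $\alpha\ne0$ in $H^n(F)$.

In the chart $x_0=z=1$, the equation of $X_0$ is $g+\pi'(y,u)=0$. Neither $z$ nor any of $x_0,\dots,x_n$ divides $\Phi_0$. So $X_0$ is integral, and $k(X_0)$ is the function field over $F$ of the form $\langle g\rangle\perp\pi'$.

The polynomial $g$ is not a square. Indeed, if $g=G_1^2$, then $G_1+G$ and $G_1-G$ are monomials, whereas $2G$ has at least three terms. Hence $\langle g\rangle\perp\pi'$ and $\pi$ have the same even dimension and different determinants, so they are not similar. By the subform theorem \cite[X.4.5]{Lam}, an anisotropic form can become hyperbolic over the function field of another form only if it contains a scalar multiple of that form. Thus $\alpha\ne0$ in $H^n(k(X_0))$.

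\begin{lemma}\label{van}
Let $L$ be a finite extension of $k(X_0)$. Let $v$ be a discrete valuation of $L$ that is trivial on $k$ and non-trivial on $F$. Then $\alpha$ vanishes over the completion $L_v$.
\end{lemma}

\begin{proof}
Let $\eta$ be the centre of $v$ on the space $\P^n_k$ with coordinates $x_0,\dots,x_n$. It is not the generic point. Let $c$ be the number of coordinates that vanish at $\eta$, and choose $j$ with $x_j(\eta)\ne0$.

If $c\ge1$ and $G(\eta)\ne0$, then $g/x_0^{d+2K}$ is a square in $L_v$, by Hensel's lemma and because $d$ is even. So $\pi\cong\langle g\rangle\perp\pi'$ is isotropic over $L_v$, and $\alpha$ vanishes.

Otherwise $c=0$ or $G(\eta)=0$. Since $G$ does not vanish identically on any coordinate subspace, $k(\eta)$ has transcendence degree less than $n-c$ over $k$. Hence $H^{n-c}(k(\eta))=0$. As $-1$ is a square, symbols are alternating, and $\alpha$ equals the symbol of the $x_i/x_j$ with $i\ne j$. Exactly $n-c$ of these entries are units, and their residues lie in $k(\eta)$. Their symbol therefore vanishes over $L_v$, and so does $\alpha$.
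\end{proof}

A valuation that is trivial on $F$ gives no residue. So Lemma \ref{van} shows that $\alpha$ is unramified over $k(X_0)$.

Now let $V\subset X_0'$ lie over the singular locus of $X_0$. Let $v$ be the valuation of $k(X_0')$ given by the exceptional divisor of the blow-up of $V$ at its generic point. Its residue field $\kappa(v)$ is purely transcendental over $k(V)$. So it suffices to show that $\alpha$ specializes to zero in $H^n(\kappa(v))$.

If $v$ is non-trivial on $F$, this follows from Lemma \ref{van}. Suppose that $v$ is trivial on $F$. If all the affine coordinates $y_i,u_\epsilon$ were integral at $v$, the centre of $v$ would lie on the smooth affine quadric $g+\pi'=0$ over $F$. It would then be a smooth point of $X_0$, which it is not. So some coordinate has negative valuation. Dividing the equation by the square of a coordinate of least valuation and reducing, we find that $\pi'$ is isotropic over $\kappa(v)$. Again $\alpha$ vanishes.

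By Lemma \ref{crit}, applied over the Witt vectors of $k$, every smooth $X_\Phi$ with $\Phi\equiv\Phi_0\pmod3$ is geometrically stably irrational. Stable rationality is unchanged by extensions of algebraically closed fields, so $X_\Phi$ is not stably rational over $\C$.

\subsection{Choice of the form}
Take $x=(1,\dots,1)$ and $z=1$. Since $y_1^2+y_2^2+y_3^2$ represents every class modulo $3$, there is a $y\in\Z^3$ such that $\xi=(x;y,z)$ is a zero of $\Phi_0$ modulo $3$. Consider the hyperplane of forms $\Phi$ with $\Phi(\xi)=0$. By adjusting the coefficient of $x_0^{d+2K}z^2$, we see that it contains an integral form congruent to $\Phi_0$ modulo $3$, and that (A1) defines a non-empty open cone in it.

Over $\overline\Q$, linear changes of $x$ and translations of $y$ by $z$ times forms of degree $K$ act transitively on the open set $z\ne0$ of $\mathbf P$. They preserve (A2) and (A3). So these two conditions hold on a dense open subset of the hyperplane. The points of a lattice coset that lie in a non-empty open cone are Zariski dense. Hence there are admissible $\Phi\equiv\Phi_0\pmod3$ with $\Phi(\xi)=0$. This proves Theorem \ref{thm2}. \qed

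\medskip
For Corollary \ref{cor1}, take $n=m=2$, any even $d\ge2$ and any $K\ge K_0d$. For Corollary \ref{cor2}, take $d=2$, $m=2^n+n-4$ and $K=m-2$, with $n\ge7$ so large that $K\ge2K_0$. Then $-K_X=L_1+2L_2$ is ample by \eqref{can}. In both cases Theorem \ref{thm1} applies to the forms given by Theorem \ref{thm2}. The constant is positive because $X$ is smooth and has a rational point. \qed

\end{document}
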